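\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algpseudocode,algorithm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Regularized Newton Methods with Componentwise Wolfe Conditions\\ for Obstacle Problems: Dimension-Free Linear Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that the discrete obstacle problem, i.e., the linear complementarity problem with an M-matrix, can be solved by a number of Newton steps that depends neither on the dimension nor on the condition number. We first propose a regularized Newton method with componentwise Wolfe conditions (RNM-CW). It solves one linear system per iteration, and its error in the maximum norm after $k$ iterations is at most $(3/4)^k$ times the initial bound. Neither symmetry nor strict complementarity is assumed. The best earlier bound known to us is $\widetilde O(n^{1/3})$ iterations for symmetric matrices of order $n$. To cover two-sided obstacles and arbitrary separable monotone terms, we then place the same regularization inside an augmented Lagrangian scheme (RNAL), which needs $O(\log\kappa\,\log(1/\ve))$ linear systems for condition number $\kappa$ and relative accuracy $\ve$. Applications include mesh-independent convergence for elliptic obstacle problems, nearly linear time for optimal stopping and stopping games on arbitrary Markov chains, and nearly linear work with polylogarithmic depth for flow diffusion on graphs.
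\end{abstract}

\section{Introduction}\label{intro}

The {\em discrete obstacle problem} asks for a vector $x\in\R^n$ such that
\begin{equation}\label{OP}
x\ge g,\qquad F(x):=Ax-b\ge0,\qquad \langle F(x),x-g\rangle=0,
\end{equation}
where $A$ is a nonsingular M-matrix. It arises from monotone discretizations of free boundary problems, from optimal stopping, and from graph clustering. For symmetric $A$, it amounts to minimizing $\vp(x):=\frac12\langle Ax,x\rangle-\langle b,x\rangle$ subject to $x\ge g$. The standard solver is the {\em semismooth Newton method}, also known in this setting as the primal-dual active set method and as policy iteration \cite{bmz,hik}. It converges globally and stops after at most about $n$ linear systems, a bound that goes back to \cite{chandra}. However, the contact set may retreat by only one layer of nodes per step, and so the iteration count grows under mesh refinement. This leads to the following question, which to our knowledge has remained open.

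\begin{quote}
{\em Is there a Newton-type method for \eqref{OP} that reaches a given accuracy after a number of linear systems independent of the size and the conditioning of $A$?}
\end{quote}

Several approaches improve on the active set method. Interior point methods need $\widetilde O(n^{1/2})$ iterations, and Vladu \cite{vladu} lowered this to $\widetilde O(n^{1/3})$ for symmetric M-matrices. Chen, Peng, and Wang \cite{cpw} obtained nearly linear sequential time for Laplacians of undirected graphs. Their algorithm recurses on sparsified nonlinear problems and does not reduce \eqref{OP} to few linear systems. Multilevel methods require a mesh hierarchy, and their known global rates deteriorate with the mesh size \cite{gk,tai}. The proximal Galerkin method \cite{ks} has a mesh-independent outer iteration, but each of its steps is a nonlinear problem. Recent global rates for regularized semismooth Newton methods, such as those in \cite{ads}, involve smoothness and growth constants of the problem.

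Our starting point is the method of Chao, Mordukhovich, Shi, and Zhang \cite{cmsz} for minimizing $C^{1,1}$ functions. They add to the generalized Hessian a term $\mu_kB_k$, where $\mu_k$ is a power of the gradient norm and $B_k$ is a freely chosen positive-definite matrix, and they select the stepsize by the Wolfe conditions \cite{wolfe}. In their analysis the regularization bounds the direction from above, while the curvature condition bounds the step from below. The two bounds are Euclidean, and the resulting linear rate depends on the conditioning.

In this paper, we impose both devices {\em coordinate by coordinate}. On the variables lying at least $r_k$ above the obstacle, our iteration reads
\[
x^{k+1}=x^k+\tau_kd^k\quad\text{with}\quad\Big(A+\frac1{r_k}\diag F(x^k)\Big)d^k=-F(x^k),
\]
and the remaining variables are frozen. It departs from \cite{cmsz} in two ways. First, the regularization matrix is the {\em diagonal matrix of the residual}, which confines $d^k$ to a cube of radius $r_k$. Second, the curvature condition is required of {\em each summand} of the usual inner product. The discrete maximum principle then takes over the role of the Lipschitz constant, and no constant of the problem enters the rate. We answer the above question affirmatively: with $r_{k+1}=\frac34r_k$, the error decays like $(3/4)^k$ for every problem \eqref{OP}.

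We next turn to general separable monotone terms, including two-sided obstacles. As in \cite{cmsz}, we embed the Newton iteration in the augmented Lagrangian method \cite{rock}. The price is a single factor $\log\kappa$, where $\kappa$ is a condition number of $A$.

Some other ingredients have classical origins. Regularization by the gradient norm appears in \cite{polyak}, diagonal terms built from the gradient in the affine scaling method \cite{cl}, and nearly active sets in the projected Newton method \cite{bert}. The least-element description of the solution comes from \cite{cv}, and monotone iterations are treated in \cite{or}. Newton steps confined to a cube were used for matrix scaling in \cite{cmtv}, where they are computed by a special box-constrained solver.

Section~\ref{sec_pre} collects the required facts on M-matrices and monotone operators. Section~\ref{sec_main} presents RNM-CW and proves the dimension-free rate, which Section~\ref{sec_concave} extends to concave nonlinearities. Section~\ref{sec_al} is devoted to RNAL. Applications are given in Section~\ref{sec_app}, and Section~\ref{sec_con} lists what remains open.

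Throughout, $\|\cdot\|$ is the maximum norm or the operator norm induced by it, and $\one$ is the vector of ones. Inequalities, absolute values, and the parts $[x]_\pm:=\max\{\pm x,0\}$ are taken componentwise. A scalar $t$ in a vector inequality stands for $t\one$. For an index set $S$, the symbols $x_S$ and $A_{SS}$ denote the corresponding subvector and principal submatrix. The notation $\widetilde O$ hides logarithmic factors.

\section{Preliminaries on M-Matrices and Monotone Operators}\label{sec_pre}

We refer to \cite{bp,rw} for background. The following normalization is in force unless stated otherwise.

\begin{assumption}\label{ass}
$A=I-P$, where $P\ge0$, $P\one\le\one$, and the spectral radius of $P$ is less than one.
\end{assumption}

This entails no loss of generality. A nonsingular M-matrix with nonnegative row sums takes this form after its rows are divided by its diagonal entries. For an arbitrary nonsingular M-matrix $A_0$, the vector $v:=A_0^{-1}\one$ is positive and $A_0\diag v$ has positive row sums. Our estimates then hold in the weighted norm $\max_i|x_i|/v_i$.

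Under Assumption~\ref{ass} we have $\|A\|\le2$ and $A^{-1}=\sum_{j\ge0}P^j\ge I$. We fix a number
\[
\kappa\ge\|A^{-1}\|=\|A^{-1}\one\|\ge1.
\]
For every index set $S$ and every diagonal matrix $W\ge0$, the Neumann series gives
\begin{equation}\label{inv}
0\le(A_{SS}+W)^{-1}=\sum_{j\ge0}\big((I+W)^{-1}P_{SS}\big)^j(I+W)^{-1}\le\sum_{j\ge0}P_{SS}^j.
\end{equation}
Also $A_{SS}\one\ge0$. Our main tool is the following form of a classical fact.

\begin{lemma}[\bf maximum principle]\label{mp}
Let $u\in\R^n$ and $t,\eta\ge0$. If $(Au)_i\le\eta$ for all $i$ with $u_i>t$, then $u\le t+\kappa\eta$.
\end{lemma}
\begin{proof}
Put $v:=[u-t\one]_+$. If $u_i>t$, then $v_i=u_i-t$ and $Pv\ge P(u-t\one)$, whence $(Av)_i\le(Au)_i-t(A\one)_i\le\eta$. Otherwise $(Av)_i=-(Pv)_i\le0$. Thus $Av\le\eta\one$, and so $v\le\eta A^{-1}\one\le\kappa\eta$.
\end{proof}

Given maximal monotone operators $\Phi_i\colon\R\rightrightarrows\R$, consider the inclusion
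\begin{equation}\label{GE}
0\in Ax+\Phi(x),\qquad\Phi(x):=\Phi_1(x_1)\times\cdots\times\Phi_n(x_n).
\end{equation}
Problem \eqref{OP} is the case $\Phi_i=-b_i+N_{[g_i,\infty)}$, where $N$ with a set as its subscript denotes the normal cone. For $\gamma>0$, define the {\em resolvent} and the {\em Yosida approximation} of $\Phi$ by
\[
J_\gamma:=(I+\gamma\Phi)^{-1},\qquad Y_\gamma:=\gamma^{-1}(I-J_\gamma).
\]
Both are single-valued on $\R^n$ and act on each coordinate separately. Their components are nondecreasing and Lipschitz continuous with moduli $1$ and $\gamma^{-1}$, respectively. Moreover,
\begin{equation}\label{yos}
w\in\Phi(x)\iff Y_\gamma(x+\gamma w)=w.
\end{equation}

\begin{lemma}[\bf existence and error bound]\label{exist}
Inclusion \eqref{GE} has a unique solution $\bar x$, and we have $\|x-\bar x\|\le\kappa\|x-J_1(Px)\|$ for all $x\in\R^n$.
\end{lemma}
\begin{proof}
The solutions are the fixed points of $T(x):=J_1(Px)$. Since $|T(x)-T(y)|\le P|x-y|$ and $P^j\to0$, some power of $T$ is a contraction. Finally, $|x-\bar x|\le|x-T(x)|+P|x-\bar x|$ yields $|x-\bar x|\le A^{-1}|x-T(x)|$.
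\end{proof}

\section{Regularized Newton Method with Componentwise Wolfe Conditions}\label{sec_main}

Let $\bar x$ be the solution of \eqref{OP}, and consider the feasible set
\[
\Omega:=\big\{x\in\R^n\;\big|\;x\ge g,\;F(x)\ge0\big\}.
\]
The following method keeps its iterates in $\Omega$ and approaches $\bar x$ from above.

\begin{algorithm}[H]
\caption{Regularized Newton method with componentwise Wolfe conditions (RNM-CW)}\label{alg1}
{\bf Input:} $\sigma\in(0,1)$, $x^0\in\Omega$, and $R_0>0$ with $\|x^0-\bar x\|\le R_0$.
\begin{algorithmic}[1]
\For{$k=0,1,\ldots$}
\State Set $r_k:=(1-\sigma)R_k$ and $S:=S_k:=\{i\;|\;x^k_i-g_i\ge r_k\}$.
\State Put $d^k_i:=0$ for $i\notin S$, and solve
\begin{equation}\label{newton}
\big(A_{SS}+r_k^{-1}\diag F_S(x^k)\big)d^k_S=-F_S(x^k).
\end{equation}
\State Take $\tau_k=1$, or any other $\tau_k>0$ such that $x^{k+1}:=x^k+\tau_kd^k$ satisfies
\begin{gather}
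x^{k+1}\in\Omega,\tag{W1}\label{W1}\\
F_i(x^{k+1})\le\sigma F_i(x^k)\;\text{ for all }\;i\in S_k\;\text{ with }\;\tau_k|d_i^k|<\sigma r_k.\tag{W2}\label{W2}
\end{gather}
\State Set $R_{k+1}:=\big(1-\sigma(1-\sigma)\big)R_k$.
\EndFor
\end{algorithmic}
\end{algorithm}

Suppose for a moment that $A$ is symmetric, so that $F=\nabla\vp$. Then \eqref{newton} is the regularized Newton equation of \cite{cmsz} in the free variables, with $\mu_kB_k=r_k^{-1}\diag\nabla\vp(x^k)$. We will see that $d^k\le0$. Hence the inequality in \eqref{W2}, multiplied by $d_i^k$, is the $i$th summand of the curvature condition $\langle\nabla\vp(x^{k+1}),d^k\rangle\ge\sigma\langle\nabla\vp(x^k),d^k\rangle$. It is waived for the coordinates that have already moved far enough. Condition \eqref{W1} implies sufficient decrease, as shown in Theorem~\ref{main}(ii).

The first lemma provides the input of the algorithm at the cost of one linear system.

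\begin{lemma}[\bf least element and starting point]\label{start}
We have $\bar x\le x$ for all $x\in\Omega$. If $y:=A^{-1}b$ and $R_0:=\|[g-y]_+\|$, then $x^0:=y+R_0\one$ belongs to $\Omega$ and satisfies $\|x^0-\bar x\|\le R_0$.
\end{lemma}
\begin{proof}
Let $x\in\Omega$ and $u:=\bar x-x$. If $u_i>0$, then $\bar x_i>g_i$, so $F_i(\bar x)=0$ and $(Au)_i=-F_i(x)\le0$. Lemma~\ref{mp} gives $u\le0$. Next, $x^0\ge g$ and $F(x^0)=R_0A\one\ge0$. Since $\bar x-y=A^{-1}F(\bar x)\ge0$, we get $y\le\bar x\le x^0$.
\end{proof}

If this $R_0$ vanishes, then $x^0$ is the solution. Otherwise the algorithm runs without obstruction.

\begin{theorem}[\bf well-posedness of RNM-CW]\label{wp}
Let $x^k\in\Omega$. Then \eqref{newton} has a unique solution, and $-r_k\le d^k\le0$. The unit stepsize satisfies \eqref{W1}, and every stepsize $\tau_k\ge1$ satisfies \eqref{W2}.
\end{theorem}
\begin{proof}
Drop the index $k$, and let $G$ be the matrix in \eqref{newton}. Since $F(x)\ge0$, it has a nonnegative inverse by \eqref{inv}. We have $0\le F_S(x)\le G(r\one)$ because $A_{SS}\one\ge0$. Applying $G^{-1}$ gives $0\le-d_S\le r$. The definition of $S$ now ensures that $x+d\ge g$.

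For $i\notin S$ we have $(Ad)_i=-(Pd)_i\ge0$, and so $F_i(x+d)\ge0$. For $i\in S$, equation \eqref{newton} gives
\begin{equation}\label{ident}
F_i(x+\tau d)=\Big(1-\tau+\frac{\tau|d_i|}{r}\Big)F_i(x).
\end{equation}
The factor in \eqref{ident} is nonnegative for $\tau=1$, which proves \eqref{W1}. It is less than $\sigma$ whenever $\tau\ge1$ and $\tau|d_i|<\sigma r$, which proves \eqref{W2}.
\end{proof}

Thus every stepsize between one and the largest feasible one is admissible. Here is our main result.

\begin{theorem}[\bf dimension-free linear convergence of RNM-CW]\label{main}
Let $\{x^k\}$ be generated by Algorithm~{\rm\ref{alg1}}. The following assertions hold:

{\bf(i)} We have $0\le x^k-\bar x\le R_k$ for all $k$. In particular, the choice $\sigma=\frac12$ gives
\[
\|x^k-\bar x\|\le\Big(\frac34\Big)^kR_0.
\]

{\bf(ii)} If $A$ is symmetric, then
\[
\vp(x^{k+1})\le\vp(x^k)+\tfrac12\tau_k\langle\nabla\vp(x^k),d^k\rangle\quad\text{and}\quad\vp(x^k)-\vp(\bar x)\le R_k\langle F(x^0),\one\rangle.
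\]

{\bf(iii)} Put $C_k:=\{i\;|\;x_i^k-g_i\le R_k\}$, and define $y^k$ by $y_i^k=g_i$ for $i\in C_k$ and $F_i(y^k)=0$ for $i\notin C_k$. Then $0\le\bar x-y^k\le R_k$. Moreover, $y^k=\bar x$ as soon as $R_k<\min\{\bar x_i-g_i\;|\;\bar x_i>g_i\}$.
\end{theorem}
\begin{proof}
The lower bound in (i) follows from \eqref{W1} and Lemma~\ref{start}. We prove the upper bound by induction. Assume that $e:=x^k-\bar x\le R_k$, and put
\[
s:=x^k-x^{k+1}\ge0,\qquad u:=(1-\sigma)e-s,\qquad t:=(1-\sigma)r_k.
\]
{\bf Claim 1:} {\em If $u_i>t$, then $i\in S_k$ and $s_i<\sigma r_k$.} Since $s_i\ge0$, we have $(1-\sigma)e_i>t$, i.e., $e_i>r_k$. Therefore $x_i^k-g_i\ge e_i>r_k$, and so $i\in S_k$. Since $(1-\sigma)e_i\le(1-\sigma)R_k=r_k$, we also have $s_i<r_k-t=\sigma r_k$.\\[1ex]
{\bf Claim 2:} {\em We have $u\le t$.} The identities $Ae=F(x^k)-F(\bar x)$ and $As=F(x^k)-F(x^{k+1})$ give
\[
Au=F(x^{k+1})-\sigma F(x^k)-(1-\sigma)F(\bar x).
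\]
If $u_i>t$, then \eqref{W2} applies to $i$ by Claim~1. Together with $F(\bar x)\ge0$, this yields $(Au)_i\le0$. The claim now follows from Lemma~\ref{mp} with $\eta=0$.\\[1ex]
Claim~2 completes the induction, because
\[
x^{k+1}-\bar x=u+\sigma e\le(1-\sigma)^2R_k+\sigma R_k=R_{k+1}.
\]

To verify (ii), use $F(x^{k+1})\ge0$ and $d^k\le0$ in the identity
\[
\vp(x^{k+1})-\vp(x^k)=\tfrac12\tau_k\langle F(x^k)+F(x^{k+1}),d^k\rangle.
\]
This gives the first inequality. By convexity and (i), we have $\vp(x^k)-\vp(\bar x)\le\langle F(x^k),x^k-\bar x\rangle\le R_k\langle F(x^k),\one\rangle$. It remains to note that $\langle F(x^k)-F(x^0),\one\rangle=\langle x^k-x^0,A\one\rangle\le0$.

In (iii), the vector $y^k$ is well defined by \eqref{inv}. It follows from (i) that $C_k$ contains every $i$ with $\bar x_i=g_i$. Thus $w:=\bar x-y^k$ satisfies $(Aw)_i=0$ for $i\notin C_k$. For $i\in C_k$ we have $w_i=\bar x_i-g_i\in[0,R_k]$. Lemma~\ref{mp}, applied to $w$ with $t=R_k$ and to $-w$ with $t=0$, gives $0\le w\le R_k$. Under the last condition in (iii), $w$ vanishes on $C_k$, and so we may take $t=0$ for $w$ as well.
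\end{proof}

\begin{remark}[\bf role of the regularization]{\rm
Without the diagonal term in \eqref{newton}, the direction may be much longer than $r_k$ and cross the obstacle. With this term, identity \eqref{ident} offers each free coordinate an alternative: it moves by a fixed fraction of $r_k$, or its residual drops by a fixed factor. The proof of Theorem~\ref{main}(i) uses only this alternative, feasibility, and $d^k\le0$.}
\end{remark}

\section{Modified RNM-CW for Concave Nonlinearities}\label{sec_concave}

The same rate holds for semilinear problems. In this section we replace $F$ in \eqref{OP} and in the definition of $\Omega$ by
\[
F(x):=Ax+\psi(x),\qquad\psi(x):=\big(\psi_1(x_1),\ldots,\psi_n(x_n)\big),
\]
where each $\psi_i\colon[g_i,\infty)\to\R$ is continuous, concave, and nondecreasing. This is \eqref{GE} with $\Phi_i=\psi_i+N_{[g_i,\infty)}$, so there is a unique solution $\bar x$. We take $\sigma=\frac12$ and $\tau_k=1$ in Algorithm~\ref{alg1}, and we replace \eqref{newton} by
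\begin{equation}\label{newton2}
\big(A_{SS}+D+r_k^{-1}\diag F_S(x^k)\big)d^k_S=-F_S(x^k),\qquad D_{ii}:=\frac{\psi_i(x^k_i)-\psi_i(x^k_i-r_k)}{r_k}.
\end{equation}
The diagonal matrix $D\ge0$ is the mean of the derivative of $\psi$ over the range of the step.

\begin{theorem}[\bf performance of the modified RNM-CW]\label{concave}
Let $x^0\in\Omega$ and $\|x^0-\bar x\|\le R_0$, which holds, e.g., for $R_0=\|x^0-g\|$. Then the iterates stay in $\Omega$ and satisfy $0\le x^k-\bar x\le(3/4)^kR_0$.
\end{theorem}
\begin{proof}
If $x\in\Omega$ and $\bar x_i>x_i$, then $(A(\bar x-x))_i=-\psi_i(\bar x_i)-(Ax)_i\le-F_i(x)\le0$. Hence $\bar x$ is the least element of $\Omega$ by Lemma~\ref{mp}.

Drop the index $k$, and assume that $x\in\Omega$ and $e:=x-\bar x\le R=2r$. As in Theorem~\ref{wp}, we get $-r\le d\le0$, $x+d\ge g$, and $F_i(x+d)\ge0$ for $i\notin S$. For $i\in S$, concavity gives $\psi_i(x_i+d_i)\ge\psi_i(x_i)+D_{ii}d_i$. Thus $F_i(x+d)\ge F_i(x)|d_i|/r\ge0$ by \eqref{newton2}, and so $x+d\in\Omega$.

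Put $u:=\frac12e+d$, and let $u_i>r/2$. Then $e_i>r$, $i\in S$, and $|d_i|<r/2$. We have $\psi_i(\bar x_i)\le\psi_i(x_i-r)$ and $F_i(\bar x)\ge0$. These facts and \eqref{newton2} give
\[
(Ae)_i\le F_i(x)-rD_{ii},\qquad(Ad)_i\le-\tfrac12F_i(x)+\tfrac12rD_{ii}.
\]
Hence $(Au)_i\le0$, and Lemma~\ref{mp} yields $u\le r/2$. Therefore $e+d=u+\frac12e\le\frac34R$.
\end{proof}

\section{Regularized Newton Augmented Lagrangian Method}\label{sec_al}

We now treat inclusion \eqref{GE} with arbitrary maximal monotone $\Phi_i$, which are accessed only through their resolvents. Without concavity, the Newton step need not preserve the sign of the residual. We therefore let the iterates pass the solution, and we show that the regularization limits how far they can go.

Given a center $z$, the multiplier estimate $-Az$ defines the mappings
\begin{equation}\label{AL}
\psi(x):=Y_\gamma(x-\gamma Az),\qquad F(x):=Ax+\psi(x).
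\end{equation}
For symmetric $A$, this $F$ is the gradient of a reduced augmented Lagrangian, which is of class $C^{1,1}$. We use the constants
\[
N:=\lceil4\ln\kappa\rceil+28,\qquad K:=8N,\qquad\gamma:=\frac1{2N}.
\]

\begin{algorithm}[H]
\caption{Regularized Newton augmented Lagrangian method (RNAL)}\label{alg2}
{\bf Input:} $z^0\in\R^n$ and $R_0>0$ with $\|z^0-\bar x\|\le R_0$; see Lemma~\ref{exist}.
\begin{algorithmic}[1]
\For{$j=0,1,\ldots$}
\State Set $z:=z^j$, $R:=2^{-j}R_0$, $r:=R/N$, $\eta:=r/(64\kappa)$, and $x^0:=z-R\one$. Define $\psi,F$ by \eqref{AL}.
\For{$k=0,\ldots,K-1$}
\State Choose a diagonal matrix $D$ with $0\le rD_{ii}\le\psi_i(x_i^k+r)-\psi_i(x_i^k)$, e.g., $D=0$.
\State With $G:=A+D+r^{-1}\diag|F(x^k)|$, find $d^k$ such that
\begin{equation}\label{inexact}
0\le d^k\le r,\qquad\big\|Gd^k-[F(x^k)]_-\big\|\le\eta/2.
\end{equation}
\State Set $x^{k+1}:=x^k+d^k$.
\EndFor
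\State Set $z^{j+1}:=x^K$.
\EndFor
\end{algorithmic}
\end{algorithm}

The next lemma supplies the counterparts of \eqref{W1} and \eqref{W2}.

\begin{lemma}[\bf existence and properties of RNAL directions]\label{dirs}
The vector $G^{-1}[F(x^k)]_-$ satisfies \eqref{inexact}. For any $d=d^k$ satisfying \eqref{inexact}, with $x=x^k$ and $F_i=F_i(x)$, we have
\begin{align}
(Ad)_i&\le[F_i]_--[F_i]_+\frac{d_i}{r}+\eta&&\text{for all }\;i,\label{A1}\\
\big(A(x+2d)\big)_i+\psi_i(x_i+r)&\ge-\eta&&\text{for all }\;i\;\text{ with }\;d_i<r/2.\label{A2}
\end{align}
\end{lemma}
\begin{proof}
The first assertion follows from $G^{-1}\ge0$ and $0\le[F(x)]_-\le G(r\one)$. By \eqref{inexact}, the number $(Ad)_i$ differs by at most $\eta/2$ from
\[
[F_i]_--\big(D_{ii}+|F_i|/r\big)d_i.
\]
This gives \eqref{A1}. If $d_i<r/2$, the displayed expression is at least $[F_i]_--\frac12|F_i|-\frac12rD_{ii}=-\frac12(F_i+rD_{ii})$. Since $F_i+rD_{ii}\le(Ax)_i+\psi_i(x_i+r)$, we arrive at \eqref{A2}.
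\end{proof}

\begin{theorem}[\bf convergence of RNAL]\label{al}
Algorithm~{\rm\ref{alg2}} satisfies $\|z^j-\bar x\|\le2^{-j}R_0$ for all $j$. Consequently, it reaches accuracy $\ve\in(0,R_0)$ after at most
\[
8\big(\lceil4\ln\kappa\rceil+28\big)\big\lceil\log_2(R_0/\ve)\big\rceil
\]
linear systems, each with a matrix obtained from $A$ by a nonnegative diagonal shift.
\end{theorem}
\begin{proof}
Assume that $\|z-\bar x\|\le R$. We have to show that $\|x^K-\bar x\|\le R/2$. Note first that $-2R\le x^0-\bar x\le0$ and $0\le x^k-x^0\le Kr=8R$. Hence
\begin{equation}\label{crude}
\|x^k-\bar x\|\le8R,\qquad\|A(x^k-\bar x)\|\le16R\quad\text{for }\;0\le k\le K.
\end{equation}
Put $\hat x:=\bar x+\gamma A(z-\bar x)$. Applying \eqref{yos} to $-A\bar x\in\Phi(\bar x)$ gives
\begin{equation}\label{hat}
\psi(\hat x)=-A\bar x,\qquad\|\hat x-\bar x\|\le2\gamma R=r.
\end{equation}
The rest of the proof consists of three claims.\\[1ex]
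{\bf Claim 1:} {\em We have $\bar x-x^K\le3r$.} Suppose that $\bar x-x^k\le M$ with $M\ge3r$, and put $u:=\bar x-x^k-2d^k$. If $u_i>M-r$, then $d_i^k<r/2$ and $\bar x_i-x_i^k>2r$. The latter gives $x_i^k+r\le\hat x_i$, and so $\psi_i(x_i^k+r)\le-(A\bar x)_i$ by \eqref{hat}. Now \eqref{A2} yields $(Au)_i\le\eta$. Lemma~\ref{mp} gives $u\le M-r+\kappa\eta\le M-r/2$, and therefore
\[
\bar x-x^{k+1}=\tfrac12\big((\bar x-x^k)+u\big)\le M-r/4.
\]
By induction, $\bar x-x^k\le\max\{2R-kr/4,\,3r\}$. For $k=K$ this is the claim.\\[1ex]
{\bf Claim 2:} {\em Fix $i$ and put $v_k:=(A(x^k-\bar x))_i$. If $x_i^k\ge\bar x_i+r$, then}
\[
[v_{k+1}]_+\le\exp(-d_i^k/r)\,[v_k]_++\eta.
\]
Indeed, we have $x_i^k\ge\hat x_i$, so $F_i:=F_i(x^k)\ge v_k$ by \eqref{hat} and the monotonicity of $\psi_i$. If $F_i\le0$, then \eqref{A1} gives $v_{k+1}\le v_k-F_i+\eta\le\eta$. If $F_i>0$, then $F_i\ge[v_k]_+$, and \eqref{A1} gives
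\[
v_{k+1}\le v_k-[v_k]_+\frac{d_i^k}{r}+\eta\le\Big(1-\frac{d_i^k}{r}\Big)[v_k]_++\eta.
\]
The claim follows in both cases.\\[1ex]
{\bf Claim 3:} {\em We have $x^K-\bar x\le R/2$.} Put $L:=\ln(128\kappa)$, and consider an index $i$ with $x_i^K-\bar x_i>(L+2)r$. Let $\ell$ be the first iteration with $x_i^\ell\ge\bar x_i+r$. Since $x^0\le\bar x$ and the steps do not exceed $r$, we have $x_i^\ell<\bar x_i+2r$. Thus $\sum_{k=\ell}^{K-1}d_i^k>Lr$. The iterates are nondecreasing, so Claim~2 applies for all $k\ge\ell$. Combined with \eqref{crude}, it gives
\[
\big(A(x^K-\bar x)\big)_i\le16R\exp(-L)+K\eta=\frac{R}{8\kappa}+\frac{R}{8\kappa}.
\]
Lemma~\ref{mp} now yields $x^K-\bar x\le(L+2)r+R/4$. Since $4(L+2)<4\ln\kappa+28\le N$, the claim follows.\\[1ex]
As $3r\le R/2$, Claims~1 and~3 complete the proof.
\end{proof}

The sign restriction on $P$ can be removed by Gremban's doubling construction \cite{gremban}.

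\begin{corollary}[\bf diagonally dominant matrices with arbitrary signs]
Let $A=I-Q$, where $I-|Q|$ satisfies Assumption~{\rm\ref{ass}} and $\kappa\ge\|(I-|Q|)^{-1}\|$. Then \eqref{GE} has a unique solution, which can be approximated within the bound of Theorem~{\rm\ref{al}} by solving linear systems of order $2n$.
\end{corollary}
\begin{proof}
Existence and uniqueness follow as in Lemma~\ref{exist} with $T(x):=J_1(Qx)$. Define
\[
\widetilde P:=\begin{pmatrix}[Q]_+&[Q]_-\\{}[Q]_-&[Q]_+\end{pmatrix},\qquad\widetilde\Phi(x,y):=\Phi(x)\times\big(-\Phi(-y)\big).
\]
We have $\widetilde P^j\one=(|Q|^j\one,|Q|^j\one)$ for all $j$, so $I-\widetilde P$ satisfies Assumption~\ref{ass} with the same $\kappa$. The components of $\widetilde\Phi$ are maximal monotone, and $(\bar x,-\bar x)$ solves \eqref{GE} with the data $I-\widetilde P$ and $\widetilde\Phi$. It remains to run RNAL on this problem from $(z^0,-z^0)$.
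\end{proof}

\section{Applications to Obstacle Problems, Optimal Stopping, and Flow Diffusion}\label{sec_app}

\subsection{Mesh Independence for Elliptic Obstacle Problems}

Consider the problem $\min\{-\Delta u-f,\,u-g\}=0$ in the cube $(0,1)^p$ with zero boundary values. Let $A_h$ be the standard $(2p+1)$-point discretization of $-\Delta$ on a uniform grid of size $h$.

\begin{corollary}[\bf mesh-independent iteration bound]
Let $\rho:=\|g\|+\|f\|/8$ and $\ve\in(0,\rho)$. For every $h$ and $p$, RNM-CW with $\sigma=\frac12$ and the starting point of Lemma~{\rm\ref{start}} finds the discrete solution to accuracy $\ve$ with at most $1+\lceil\log_{4/3}(\rho/\ve)\rceil$ linear systems.
\end{corollary}
\begin{proof}
The data $A:=\frac{h^2}{2p}A_h$ and $b:=\frac{h^2}{2p}f$ satisfy Assumption~\ref{ass}. The grid function $w(\xi):=\frac12\xi_1(1-\xi_1)$ obeys $A_hw\ge\one$ and $w\le\frac18$. Thus $\|A^{-1}b\|\le\|f\|/8$ and $R_0\le\rho$, and Theorem~\ref{main}(i) applies.
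\end{proof}

The same argument works for every discretization that produces an M-matrix with nonnegative row sums and keeps $A^{-1}b$ bounded. No mesh hierarchy and no regularity of the free boundary are involved.

\subsection{Nearly Linear Work}

We count arithmetic operations on real numbers and rely on the following known result. The cited papers measure errors in Euclidean or energy norms. Passing to the maximum norm changes $\delta$ by a factor polynomial in $n\chi$, which does not affect the statement.

\begin{proposition}[\bf fast linear solvers]\label{solvers}
Let $G$ be a nonsingular M-matrix of order $n$ with $G\one\ge0$ and $m$ nonzero entries. Let $\chi\ge\|G\|\|G^{-1}\|$ and $\delta\in(0,\frac12)$ be given.

{\bf(i)} {\rm\cite{ajss,ckk}} A randomized algorithm finds, for a given $c\in\R^n$ and with probability at least $\frac12$, a vector $\tilde d$ with $\|\tilde d-G^{-1}c\|\le\delta\|G^{-1}c\|$ in $m\polylog(n\chi/\delta)$ operations.

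{\bf(ii)} {\rm\cite{ps}} If $G$ is symmetric, this work bound can be achieved with parallel depth $\polylog(n\chi/\delta)$.
\end{proposition}

\begin{theorem}[\bf work and depth of RNAL]\label{work}
Suppose that $A$ has $m$ nonzero entries, that $\kappa$ is given, and that each scalar resolvent is evaluated in $O(1)$ operations. Then \eqref{GE} can be solved to accuracy $\ve\in(0,R_0/2)$ with expected work $m\polylog(2n\kappa)\log(R_0/\ve)$. For symmetric $A$, the expected depth is $\polylog(2n\kappa)\log(R_0/\ve)$.
\end{theorem}
\begin{proof}
Run RNAL with $D=0$. By \eqref{crude}, \eqref{hat}, and the Lipschitz continuity of $\psi$ with modulus $2N$,
\[
\|F(x^k)\|\le\|A(x^k-\bar x)\|+\|\psi(x^k)-\psi(\hat x)\|\le16R+2N(8R+r)\le17NR.
\]
Hence $\|G\|\le18N^2$, while $\|G^{-1}\|\le\kappa$ by \eqref{inv}. Apply Proposition~\ref{solvers} with $c=[F(x^k)]_-$ and $\delta=(2304\kappa N^2)^{-1}$, and project the output onto $[0,r]^n$. The exact solution lies in this cube, so the projected vector is within $\delta r$ of it. Its residual is therefore at most $18N^2\delta r=\eta/2$, which is \eqref{inexact}. A failed solve is detected by this test and repeated. All other steps take $O(m)$ work and $O(\log(2n))$ depth per inner iteration, and Theorem~\ref{al} bounds the number of iterations.
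\end{proof}

\subsection{Optimal Stopping and Stopping Games}

Let $P$ be the transition matrix of a killed or discounted Markov chain. Then $\|A^{-1}\|$ is its largest expected lifetime. With running reward $b$ and stopping reward $g$, the value of the optimal stopping problem solves $x=\max\{g,b+Px\}$, which is \eqref{OP}. If $b=0$ and $0\le g\le1$, then $R_0\le1$ in Lemma~\ref{start}. By Theorem~\ref{main}, the value is then found to accuracy $\ve\in(0,1)$ after $\lceil\log_{4/3}(1/\ve)\rceil$ linear systems, whatever the number of states and the discount factor. The vector $y^k$ in Theorem~\ref{main}(iii) is the value of stopping on first entry to $C_k$, so this rule is $R_k$-optimal.

Suppose next that an opponent may also stop the chain by paying $\bar g\ge g$. The value of this game solves $x=\min\{\bar g,\max\{g,b+Px\}\}$, which is \eqref{GE} with $\Phi_i=-b_i+N_{[g_i,\bar g_i]}$. Theorem~\ref{work} solves both problems in nearly linear time, with polylogarithmic dependence on the lifetime. The chain need not be reversible, whereas the results of \cite{cpw,vladu} require symmetry.

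\subsection{Flow Diffusion}

The dual form of the $\ell_2$ flow diffusion problem \cite{fwy} is
\begin{equation}\label{fd}
\text{minimize }\;\vp(x):=\tfrac12\langle\mathcal Lx,x\rangle-\langle b,x\rangle\;\text{ subject to }\;x\ge0,
\end{equation}
where $\mathcal L$ is a graph Laplacian and $\langle b,\one\rangle\le0$. The parallel algorithm of \cite{vladu} has depth $\widetilde O(n^{1/3})$ and work $\widetilde O(mn^{1/3})$. We remove the factor $n^{1/3}$ from both bounds.

\begin{corollary}[\bf parallel flow diffusion]
Let the graph be simple and connected, with $n\ge2$ vertices, $m$ edges, and weights in $[1,U]$. Let $\|b\|\le U$ and $\ve\in(0,1)$. Then a feasible point of \eqref{fd} with objective error at most $\ve$ can be found with expected work $m\polylog(nU/\ve)$ and expected depth $\polylog(nU/\ve)$.
\end{corollary}
\begin{proof}
Subtracting $(\min_ix_i)\one$ from a feasible $x$ does not increase $\vp$. If $\min_ix_i=0$, the Cauchy--Schwarz inequality along a path gives $\vp(x)\ge\|x\|^2/(2n)-nU\|x\|$. Since $\vp(0)=0$, problem \eqref{fd} has a minimizer $x^*$ with $\|x^*\|\le2n^2U$.

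Put $\delta:=\ve/(4n^5U^2)$, and let $\bar x$ minimize $\vp(x)+\frac\delta2\|x\|_2^2$ over $x\ge0$. Comparison with $x^*$ gives $\vp(\bar x)\le\vp(x^*)+\ve/2$ and $\|\bar x\|\le\|x^*\|_2\le2n^3U$. The vector $\bar x$ solves \eqref{OP} with $g=0$, the symmetric matrix $A:=(\mathcal L+\delta I)/(nU)$, and the right-hand side $b/(nU)$. Assumption~\ref{ass} holds with $\kappa=nU/\delta$.

On the unit ball around $\bar x$, the function $\vp$ has a Lipschitz constant $\Lambda\ge1$ polynomial in $nU$. Apply Theorem~\ref{work} with $z^0=0$, $R_0=2n^3U$, and accuracy $\ve/(2\Lambda)$, and return the positive part of the output.
\end{proof}

\section{Conclusions}\label{sec_con}

Imposing residual regularization and the Wolfe curvature condition coordinate by coordinate gives a Newton method for M-matrix obstacle problems with the universal rate $3/4$. The rate persists for concave nonlinearities. For arbitrary separable monotone terms, we lose one factor $\log\kappa$, and we do not know whether this factor is necessary for two-sided obstacles. The dimension-free bounds assume exact linear solves, while the running time bounds allow inexact ones and depend polylogarithmically on $\kappa$. All the proofs rest on the maximum principle, so they do not cover general positive-definite matrices, such as those of higher-order finite elements. The constants in RNAL have not been optimized, and numerical testing of both methods remains to be done.

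\begin{thebibliography}{99}\small
\bibitem{ajss} A. Ahmadinejad, A. Jambulapati, A. Saberi, and A. Sidford, Perron--Frobenius theory in nearly linear time: positive eigenvectors, M-matrices, graph kernels, and other applications, Proc. SODA, 2019.
\bibitem{ads} A. Alphonse, P. Dvurechensky, and C. Sirotenko, Skip the Hessian, keep the rates: globalized semismooth Newton with lazy Hessian updates, arXiv:2602.08069, 2026.
\bibitem{bp} A. Berman and R. J. Plemmons, {\em Nonnegative Matrices in the Mathematical Sciences}, SIAM, 1994.
\bibitem{bert} D. P. Bertsekas, Projected Newton methods for optimization problems with simple constraints, SIAM J. Control Optim. 20 (1982), 221--246.
\bibitem{bmz} O. Bokanowski, S. Maroso, and H. Zidani, Some convergence results for Howard's algorithm, SIAM J. Numer. Anal. 47 (2009), 3001--3026.
\bibitem{chandra} R. Chandrasekaran, A special case of the complementary pivot problem, Opsearch 7 (1970), 263--268.
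\bibitem{cmsz} M. Chao, B. S. Mordukhovich, Z. Shi, and J. Zhang, Coderivative-based Newton methods with Wolfe linesearch for nonsmooth optimization, arXiv preprint, July 2024.
\bibitem{cpw} L. Chen, R. Peng, and D. Wang, 2-norm flow diffusion in near-linear time, Proc. FOCS, 2021.
\bibitem{ckk} M. B. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. B. Rao, and A. Sidford, Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations, Proc. FOCS, 2018.
\bibitem{cmtv} M. B. Cohen, A. Madry, D. Tsipras, and A. Vladu, Matrix scaling and balancing via box constrained Newton's method and interior point methods, Proc. FOCS, 2017.
\bibitem{cl} T. F. Coleman and Y. Li, An interior trust region approach for nonlinear minimization subject to bounds, SIAM J. Optim. 6 (1996), 418--445.
\bibitem{cv} R. W. Cottle and A. F. Veinott, Polyhedral sets having a least element, Math. Program. 3 (1972), 238--249.
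\bibitem{fwy} K. Fountoulakis, D. Wang, and S. Yang, $p$-norm flow diffusion for local graph clustering, Proc. ICML, 2020.
\bibitem{gk} C. Gr\"aser and R. Kornhuber, Multigrid methods for obstacle problems, J. Comput. Math. 27 (2009), 1--44.
\bibitem{gremban} K. D. Gremban, {\em Combinatorial Preconditioners for Sparse, Symmetric, Diagonally Dominant Linear Systems}, Ph.D. thesis, Carnegie Mellon University, 1996.
\bibitem{hik} M. Hinterm\"uller, K. Ito, and K. Kunisch, The primal-dual active set strategy as a semismooth Newton method, SIAM J. Optim. 13 (2002), 865--888.
\bibitem{ks} B. Keith and T. M. Surowiec, Proximal Galerkin: a structure-preserving finite element method for pointwise bound constraints, Found. Comput. Math., 2024.
\bibitem{or} J. M. Ortega and W. C. Rheinboldt, {\em Iterative Solution of Nonlinear Equations in Several Variables}, Academic Press, 1970.
\bibitem{ps} R. Peng and D. A. Spielman, An efficient parallel solver for SDD linear systems, Proc. STOC, 2014.
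\bibitem{polyak} R. A. Polyak, Regularized Newton method for unconstrained convex optimization, Math. Program. 120 (2009), 125--145.
\bibitem{rock} R. T. Rockafellar, Augmented Lagrangians and applications of the proximal point algorithm in convex programming, Math. Oper. Res. 1 (1976), 97--116.
\bibitem{rw} R. T. Rockafellar and R. J-B. Wets, {\em Variational Analysis}, Springer, 1998.
\bibitem{tai} X.-C. Tai, Rate of convergence for some constraint decomposition methods for nonlinear variational inequalities, Numer. Math. 93 (2003), 755--786.
\bibitem{vladu} A. Vladu, Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices, Proc. STOC, 2025.
\bibitem{wolfe} P. Wolfe, Convergence conditions for ascent methods, SIAM Rev. 11 (1969), 226--235.
\end{thebibliography}
\end{document}
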